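\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corll}[subsection]{Corollary}
\newenvironment{ex}{\smallskip\noindent\refstepcounter{subsection}%
{\bf\thesubsection}~~{\sc Example.}}{\smallskip}
\newenvironment{proof}{\noindent{\em Proof.}}{~$\square$\medskip}

\newcommand{\D}{{\mathcal D}^b_{\rm coh}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\Ho}{{\mathcal H}o\,}
\newcommand{\An}{{\rm An}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\hD}{\widehat\Delta}

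\begin{document}

\title{\Large\sc Analytic Functors, Fourier--Mukai Kernels, and Derived Partners of Compact Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a representability theorem of Orlov--To\"en type for arbitrary compact complex manifolds: the convergent $A_\infty$-functors between the DG-categories of $\dbar$-superconnections on $X$ and $Y$ form a category equivalent to $\D(X\times Y)$. It is enough to require convergence at the structure sheaves of points. We deduce that these DG-categories are saturated in the analytic sense, and that their analytic equivalence class determines the manifold up to countably many possibilities.
\end{abstract}

\section{Introduction}

The study of derived equivalences of smooth projective varieties rests on the fact that they have kernels. Orlov \cite{O1} proved that every exact equivalence $\D(X)\to\D(Y)$ is a Fourier--Mukai transform
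$$
\Phi_P(M)=\RR p_{Y*}(p_X^*M\otimes^{\mathbb L}P),
$$
and To\"en \cite{T} proved that the whole category of functors between the DG-enhancements is $\D(X\times Y)$. The aim of this paper is to find and prove the corresponding theorem for compact complex manifolds.

Without further conditions both statements are false. First, Verbitsky \cite{V} showed that generic K3 surfaces all have the same category of coherent sheaves. So a continuum of manifolds can share one derived category, and the equivalences between them have no kernels. In algebraic geometry there are at most countably many varieties with a given derived category \cite{AT}.

Second, even functors to vector spaces need not be representable. Bondal and Van den Bergh \cite{BVdB} found such functors on surfaces without curves. To\"en and Vaqui\'e \cite{TV} showed that the DG-enhancement of $\D(X)$ is saturated only when $X$ is an algebraic space.

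Bondal and Rosly \cite{BR} asked how much complex geometry the derived category can retain in spite of this. They suggested that the missing structure lies in a particular enhancement, the DG-category $\C_X$ of flat $\dbar$-superconnections, which was also introduced by Block \cite{Bl}. It is {\em twist-closed}: an object twisted by any solution of the Maurer--Cartan equation is again an object. Quasi-equivalences ignore this property. To test the suggestion one therefore needs a class of functors that respects twisting.

An $A_\infty$-functor transforms a twisting cochain $\alpha$ into a formal power series in $\alpha$. We call the functor {\em analytic} if this series, and the accompanying series for morphisms, have a positive radius of convergence at each object. Our main result (Theorem \ref{main}) is an equivalence
$$
\D(X\times Y)\simeq\Ho\An(\C_X,\C_Y),
$$
where the right-hand side is the homotopy category of analytic functors. Here $X$ and $Y$ are any compact complex manifolds. Moreover, convergence at the structure sheaves of points already forces a functor to have a kernel.

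This removes both defects mentioned above. Every analytic functor from $\C_X$ to finite complexes of vector spaces is representable. Our second result (Theorem \ref{count}) says that only countably many manifolds $Y$ admit an analytic equivalence $\C_Y\to\C_X$, or even a fully faithful analytic functor. By Lesieutre's example \cite{L}, countable cannot be replaced by finite. We also obtain analytic forms of the reconstruction theorems and of Orlov's finiteness theorem for abelian varieties.

The algebraic proofs use an ample sequence or a generator, and here there may be neither. We use the diagonal instead, viewed as the family of all points of $X$. Convergence allows us to apply a functor to this family locally, and the results glue to a kernel. The identity of any object is an integral over $X$ of morphisms which factor through points. A continuous functor commutes with this integral, and so it is determined by its kernel.

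The closest earlier work goes from kernels to functors. Antweiler and Block \cite{AB} show that kernels induce $A_\infty$-functors between categories of superconnections, in greater generality than we need, and propose kernel equivalence as the appropriate equivalence relation. Theorem \ref{main} characterizes this relation intrinsically for complex manifolds. Kernels are also available for the large categories of analytic sheaves of Clausen and Scholze \cite{CS}, but a functor given on coherent complexes has no evident extension to those categories. Convergence of $A_\infty$-structures at a fixed object is familiar from deformation theory \cite{F,Td}. Our gluing follows the method of twisting cochains of Toledo and Tong \cite{TT}. In Section \ref{partners} we use the idea, found in \cite{TV}, that a manifold is an open part of its moduli space of complexes.

We do not classify the non-analytic equivalences. We also leave open whether a partner of a K\"ahler manifold is always bimeromorphic to a K\"ahler manifold.

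\section{Analytic Functors}

This section fixes notation for superconnections and $A_\infty$-functors and introduces the convergence condition. The letters $X,Y,Z$ denote compact connected complex manifolds.

\subsection{\sc Superconnections}

Let $A_X$ be the Fr\'echet DG-algebra of smooth $(0,\bullet)$-forms on $X$. An object of $\C_X$ is a DG-module $M$ over $A_X$ consisting of the $(0,\bullet)$-forms with values in a graded smooth vector bundle of finite total rank. Its differential $\bar D$ is a flat $\dbar$-superconnection. We write $\Hom(M,N)$ for the Fr\'echet complex of $A_X$-linear maps, and $d$ for its differential. The restriction of $M$ to a point is a finite complex of finite-dimensional spaces, called the {\em fibre}.

By \cite{Bl} and \cite[Theorem 3.7]{BR}, there is an equivalence $\Ho\C_X\simeq\D(X)$. Locally, every superconnection is isomorphic to the Dolbeault complex of a finite complex of free $\O$-modules \cite[Corollary 3.10]{BR}. Hence pull-backs, tensor products and duals of superconnections compute the derived operations. A superconnection on $Z\times Y$, regarded as an $A_Y$-module, computes the derived direct image. We omit pull-backs along projections from the notation.

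By compactness and partitions of unity, a DG-module over $A_X$ is the same as a sheaf of DG-modules over the Dolbeault algebra. A closed morphism of degree zero is a {\em weak equivalence} if it is an isomorphism on cohomology sheaves.

\begin{lemma}\label{basic}
(i) Let $M\in\C_X$ and let $\K$ be a bounded DG-module over $A_X$. Then $\Hom_{A_X}(M,\K)$ computes $\RR\Hom_{\O_X}(M,\K)$. In particular, if $\K$ has coherent cohomology, there is a weak equivalence $K\to\K$ with $K\in\C_X$.

(ii) A flat superconnection on a complex manifold, compact or not, is contractible if and only if all its fibres are exact.
\end{lemma}

\begin{proof}
(i) Locally $M$ is the Dolbeault complex of a finite free complex $E$. The sheaf of homomorphisms from $M$ to $\K$ over the Dolbeault algebra is then ${\mathcal H}om_\O(E,\K)$, which computes $\RR{\mathcal H}om_\O(M,\K)$. This is a bounded complex of fine sheaves, so we can take global sections. For the last assertion, choose $K$ isomorphic to $\K$ in the derived category and represent the isomorphism.

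(ii) Exactness of the fibres gives a smooth fibrewise contraction $h$. Then $[\bar D,h]=1+\nu$, where $\nu$ raises the form degree and is therefore nilpotent. So $h(1+\nu)^{-1}$ is a contraction. The converse is clear.
\end{proof}

\subsection{\sc $A_\infty$-Functors and Twisting}

It is convenient to enlarge the target category. Let $\F_Y$ be the DG-category of bounded Fr\'echet DG-modules over $A_Y$ and continuous $A_Y$-linear maps. It contains $\C_Y$ as a full subcategory.

Suppose that $V$ and $W$ assign an object of $\F_Y$ to each object of $\C_X$. A {\em cochain} $\phi:V\to W$ of degree $k$ is a collection of continuous multilinear maps of degree $k-r$,
$$
\phi_r:\Hom(M_{r-1},M_r)\times\dots\times\Hom(M_0,M_1)\times V(M_0)\to W(M_r),\qquad r\ge0,
$$
which are $A_Y$-linear in the last argument. We write their values as $\phi(a_r,\dots,a_1)v$. The product and the differential are
\begin{align*}
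(\psi\phi)(a_r,\dots,a_1)&=\sum_{j=0}^r\pm\psi(a_r,\dots,a_{j+1})\phi(a_j,\dots,a_1),\\
(\delta\phi)(a_r,\dots,a_1)&=[\bar D,\phi(a_r,\dots,a_1)]\\
&\quad+\sum\pm\phi(\dots,da_i,\dots)+\sum\pm\phi(\dots,a_{i+1}a_i,\dots).
\end{align*}
The signs are those of the bar construction, in which $a_i$ has degree $|a_i|-1$.

A {\em functor} is an assignment $V$ together with a cochain $f:V\to V$ of degree one such that
$$
f_0=0,\qquad \delta f+f^2=0,
$$
and such that each $f_1(1_M)$ is a homotopy equivalence. Since $f_1(1_M)$ is idempotent up to homotopy, it is then homotopic to the identity. The cochains from $(V,f)$ to $(W,g)$ form a complex with differential $\delta\phi+g\phi-(-1)^{|\phi|}\phi f$. Apart from continuity, these are the usual definitions of cohomologically unital $A_\infty$-functors and their transformations \cite[Chapter I]{S}.

Given endomorphisms $\alpha_i\in\End^1(M_i)$, consider the formal series
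\begin{equation}\label{twist}
\phi^\alpha(a_r,\dots,a_1)=\sum_{n_0,\dots,n_r\ge0}
\phi(\alpha_r^{n_r},a_r,\alpha_{r-1}^{n_{r-1}},\dots,a_1,\alpha_0^{n_0}),
\end{equation}
where $\alpha^n$ stands for $n$ repetitions of the argument $\alpha$. For $r=0$ we denote it by $\phi^\alpha_0$. If $\alpha$ solves the Maurer--Cartan equation in $\End(M)$, then $f_0^\alpha$ solves it formally in $\End(V(M))$.

\begin{defn}\label{def}
Let $\Sigma$ be a class of objects of $\C_X$. Put $B_M=\{0\}$ for $M\notin\Sigma$. A cochain $\phi$ is {\em $\Sigma$-analytic} if one can choose a convex balanced open neighbourhood $B_M$ of zero in $\End^1(M)$ for each $M\in\Sigma$, so that all the series
$$
\phi^\alpha(a_r,\dots,a_1)v,\qquad \alpha_i\in B_{M_i},
$$
converge absolutely and uniformly on compact sets of arguments $(\alpha,a,v)$. A functor $(V,f)$ is $\Sigma$-analytic if $f$ is.

We say {\em analytic} when $\Sigma$ consists of all objects, and {\em analytic at points} when it consists of the objects isomorphic in $\D(X)$ to some $\O_x$.
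\end{defn}

It is essential that $B_M$ does not depend on the other objects in the chain $M_0,\dots,M_r$. This is what will allow us to compare the value of a functor at a point with its values at nearby points.

A map on an open subset of a Fr\'echet space is called holomorphic if it is continuous and holomorphic on complex lines. The condition of Definition \ref{def} is equivalent to each of the following:
\begin{itemize}
\item the terms of the series are bounded on compact sets of arguments;
\item the series is the Taylor expansion in $\alpha$ of a holomorphic map of $(\alpha,a,v)$.
\end{itemize}
Indeed, a compact subset of $B_M$ stays in $B_M$ after a slight dilation. So bounded terms give geometric convergence, and Cauchy's inequalities bound the Taylor terms of a holomorphic map.

The definitions give the formal identities
\begin{equation}\label{ident}
\begin{split}
(\psi\phi)^\alpha&=\psi^\alpha\phi^\alpha,\\
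(\delta\phi)^\alpha&=\delta_\alpha(\phi^\alpha)+\sum_i\pm\phi^\alpha(\dots,a_{i+1},\,d\alpha_i+\alpha_i^2,\,a_i,\dots).
\end{split}
\end{equation}
Here $\delta_\alpha$ is obtained from $\delta$ by replacing $da_i$ with $da_i+\alpha_ia_i-(-1)^{|a_i|}a_i\alpha_{i-1}$. Thus $\Sigma$-analytic functors and $\Sigma$-analytic cochains form a DG-category $\An_\Sigma(\C_X,\F_Y)$. It has shifts and cones, formed objectwise. Let $\An_\Sigma(\C_X,\C_Y)$ be the full subcategory of functors with values in $\C_Y$.

\begin{ex}
A continuous DG-functor is analytic, because its series are finite. This covers pull-backs and tensor products. A direct image is a DG-functor to $\F_Y$, and it acquires higher components when we move its values into $\C_Y$.
\end{ex}

\begin{ex}
Continuity alone is no restriction. Hodge theory gives continuous $A_\infty$-equivalences between $\C_X$ and its minimal model, whose morphism spaces are finite-dimensional. So every $A_\infty$-functor $\C_X\to\C_Y$ is isomorphic to a continuous one.
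\end{ex}

\begin{lemma}\label{invert}
Let $\nu:V\to V$ be a $\Sigma$-analytic cochain of degree zero with $\nu_0=0$. Suppose that, for each $M\in\Sigma$, the map $(\alpha,v)\mapsto(1+\nu_0^\alpha)^{-1}v$ exists and is holomorphic for $\alpha$ near zero. Then the cochain $(1+\nu)^{-1}$ is $\Sigma$-analytic. The hypothesis always holds if $V$ takes values in $\C_Y$.
\end{lemma}

\begin{proof}
The sum $\sum(-\nu)^k$ is finite in each component. Its twist, evaluated on $(a_r,\dots,a_1)$, is the Taylor expansion of a finite sum of products
$$
\pm R\,\nu^\alpha(\dots)\,R\cdots R\,\nu^\alpha(\dots)\,R .
$$
The sum runs over the divisions of $(a_r,\dots,a_1)$ into non-empty blocks, and $R=(1+\nu_0^\alpha)^{-1}$ is taken at the appropriate object. Each product is holomorphic.

For $N\in\C_Y$, the algebra $\End^0(N)$ consists of the sections of a bundle of finite-dimensional algebras on the compact manifold $Y$. So inversion is holomorphic near $1$.
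\end{proof}

\begin{corll}\label{object}
A closed morphism of degree zero in $\An_\Sigma(\C_X,\C_Y)$ which is a weak equivalence on every object is invertible in the homotopy category.
\end{corll}

\begin{proof}
Its cone $(G,g)$ has contractible values. Choose contractions, and regard them as a cochain $h$ with only the component $r=0$. The differential of $h$ is $1+\nu$, where $\nu=gh+hg$. By Lemma \ref{invert}, $h(1+\nu)^{-1}$ is a $\Sigma$-analytic contraction of $G$.
\end{proof}

\section{Representability by Kernels}

In this section $\Sigma$ is any class containing all objects isomorphic to structure sheaves of points. In the proofs we drop it from the terminology.

\subsection{\sc The Functor Attached to a Kernel}

Let $q:Z\to X$ be a holomorphic map and $P\in\C_{Z\times Y}$. The formula
$$
V_P(M)=q^*M\otimes P,\qquad\text{regarded as an $A_Y$-module},
$$
defines a continuous DG-functor $\C_X\to\F_Y$. For $Z=X$ and $q={\rm id}$ it induces $\Phi_P$.

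\begin{prop}\label{finite}
In $\Ho\An_\Sigma(\C_X,\F_Y)$, the functor $V_P$ is isomorphic to a functor with values in $\C_Y$.
\end{prop}

\begin{proof}
For each $M$, Lemma \ref{hodge} of the Appendix gives an object $N(M)\in\C_Y$, mutually inverse homotopy equivalences $i:N(M)\to V_P(M)$ and $p:V_P(M)\to N(M)$, and a homotopy $h$ with $[\bar D,h]=1-ip$. Moreover, $(1+h\alpha)^{-1}$ is holomorphic for small $\alpha\in\End^1(M)$.

Regard $i,p,h$ as cochains, and let $f$ be the cochain of $V_P$. By Lemma \ref{invert}, $R=(1+hf)^{-1}$ is analytic. We use the formulas of the homological perturbation lemma:
$$
f'=pfRi,\qquad i'=Ri,\qquad p'=p(1-fRh),\qquad h'=Rh .
$$
From $\delta f=-f^2$ and $\delta h=1-ip$ we get $\delta R=-fR+RipfR$. Substitution shows that $\delta f'+f'^2=0$, that $i'$ and $p'$ are closed morphisms between $(N,f')$ and $V_P$, and that $h'$ has differential $1-i'p'$. Finally, $p'i'$ is invertible by Corollary \ref{object}. Hence so is $i'$.
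\end{proof}

In particular, Corollary \ref{object} remains true when the source or the target has the form $V_P$.

\begin{theo}\label{main}
Let $X$ and $Y$ be compact complex manifolds. Then $P\mapsto V_P$ induces an equivalence of triangulated categories
$$
\D(X\times Y)\xrightarrow{\ \sim\ }\Ho\An_\Sigma(\C_X,\C_Y).
$$
In particular, a functor $\C_X\to\C_Y$ which is analytic at points has a kernel, unique up to isomorphism, and is isomorphic to an analytic functor.
\end{theo}

The proof has three steps. We first apply a functor to the family of points of $X$ and obtain a candidate for its kernel. We then compare the functor with the transform defined by this kernel, using integration over $X$. Finally, the naturality of the comparison gives full faithfulness.

\subsection{\sc Applying a Functor to a Family}

Let $U$ be a complex manifold, possibly non-compact. For a Fr\'echet complex $H$, let $A(U,H)$ be the Dolbeault complex with values in $H$, and $A_c(U,H)$ its compactly supported part.

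A {\em family} over $U$ is a pair $(M,\tau)$, where $M\in\C_X$ and $\tau\in A(U,\End M)$ is a solution of the Maurer--Cartan equation of total degree one. It defines a flat superconnection on $X\times U$. Morphisms of families are the morphisms of these superconnections. Let $\tau^0:U\to\End^1(M)$ be the component of $\tau$ of form degree zero along $U$. Given neighbourhoods $B_M$, we call the family {\em small} if $\tau^0(U)\subset B_M$. The constant families $M=(M,0)$ are small.

Let $\phi$ be analytic with these neighbourhoods. Extend it multilinearly over the forms on $U$. For a chain of morphisms between small families, define $\phi^\tau$ by \eqref{twist} with $\tau$ in place of $\alpha$.

This series converges in the $C^\infty$ topology. Indeed, the components of $\tau$ of positive form degree occur at most $\dim U$ times in any term, and a derivative of order $k$ along $U$ affects at most $k$ of the entries $\tau^0$. Treat all these entries as additional arguments $a_i$. Then each derivative of the series is a finite sum of series from Definition \ref{def}.

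The last sum in \eqref{ident} now vanishes by the Maurer--Cartan equation. Consequently an analytic functor $(V,f)$ induces an $A_\infty$-functor, possibly non-unital, from small families to DG-modules over $A(U,A_Y)$. It is given by $f^\tau$ on morphisms and by
\begin{equation}\label{family}
V(M,\tau)=\bigl(A(U,V(M)),\ \dbar+\bar D+f_0^\tau\bigr)
\end{equation}
on objects. The operation $\phi\mapsto\phi^\tau$ respects products and the differentials of transformations. It commutes with restriction to open subsets and to points of $U$. It extends to one-sided twisted complexes of small families, by inserting their twisting cochains as well; only finitely many such insertions are possible.

If $V$ takes values in $\C_Y$, then \eqref{family} is a flat superconnection on $U\times Y$.

\subsection{\sc The Kernel of a Functor}

Let $S$ be a second copy of $X$, and choose $\Delta\in\C_{X\times S}$ representing the structure sheaf of the diagonal. Its restriction $\Delta_s$ to $X\times\{s\}$ represents $\O_s$, so it belongs to $\Sigma$. Near $s$, a smooth trivialization along $S$ identifies $\Delta$ with a family $(\Delta_s,\tau)$ such that $\tau^0(s)=0$.

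Consider finitely many analytic functors, each with values in $\C_Y$ or of the form $V_P$, and finitely many analytic cochains between them. Choose common neighbourhoods $B_M$. A finite open cover $S=\bigcup U_i$, with identifications of $\Delta|_{X\times U_i}$ with families $(M_i,\tau_i)$, is {\em admissible} for these data if
\begin{itemize}
\item[(a)] the families $(M_i,\tau_i)$ are small;
\item[(b)] for each of the functors, the endomorphism $f^\tau(1)$ of $V(M_i,\tau_i)$ is a homotopy equivalence.
\end{itemize}
Admissible covers exist. Condition (a) holds near $s$ for the family just described. Condition (b) is trivial for $V_P$. For a functor with values in $\C_Y$, the map $f^\tau(1)$ restricts to $f_1(1)$ over $s$. Its cone therefore has exact fibres along $\{s\}\times Y$, and hence on $U\times Y$ for a neighbourhood $U$ of $s$. Now apply Lemma \ref{basic}(ii) and the compactness of $S$.

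Fix an admissible cover. For $I=\{i_0<\dots<i_k\}$, put $U_I=U_{i_0}\cap\dots\cap U_{i_k}$ and $M_I=M_{i_0}$. The \v Cech complex of compactly supported sections of $\Delta$ takes the form
$$
\hD=\bigoplus_I A_c(U_I,M_I)[k],\qquad \varepsilon:\hD\to\Delta .
$$
Its differential is twisted by the $\tau_{i_0}$ and by the \v Cech differential. We denote their sum again by $\tau$. Each entry of the \v Cech differential goes from $I$ to a subset $J\subset I$. It is an isomorphism of families over $U_I$, followed by extension by zero.

The germ of $\hD$ at $s\in S$ is the germ of $\Delta$ tensored with the chain complex of the simplex on $\{i:s\in U_i\}$. It is a one-sided twisted complex of germs of small families, and $\varepsilon$ is a homotopy equivalence on these germs. We define
$$
\K_V=\Bigl(\bigoplus_I A_c(U_I,V(M_I))[k],\ \dbar+\bar D+f_0^\tau\Bigr),\qquad \K(\phi)=\phi_0^\tau .
$$
Every term of these series which starts at the summand $I$ is computed on $U_I$ and then extended by zero. The same rule defines $\phi^\tau$ on morphisms between $\hD$ and constant families. All the identities of the preceding subsection hold for $\hD$, since they can be checked on germs. Thus $\K_V$ is a bounded DG-module over $A_{S\times Y}$, and $\K$ respects products and differentials.

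\begin{lemma}\label{kernel}
(i) If $F$ takes values in $\C_Y$, then $\K_F$ has coherent cohomology, and its derived restriction to $\{s\}\times Y$ is isomorphic to $F(\Delta_s)$. If all $F(\Delta_s)$ are contractible, then $\K_F$ is weakly equivalent to zero.

(ii) For $P\in\C_{X\times Y}$, there is an isomorphism $\K_{V_P}\simeq P$ in $\D(S\times Y)$, natural in $P$.
\end{lemma}

\begin{proof}
(i) On a one-sided twisted complex of the families $(M_i,\tau_i)$, the map $f^\tau(1)$ is triangular, and its diagonal entries are homotopy equivalences by (b). So it is a homotopy equivalence. It follows that $F$ preserves homotopy equivalences between such twisted complexes.

Over $U_i$, the inclusion of the summand $I=\{i\}$ into $\hD$ is a homotopy equivalence on each germ. Applying $F$, we get a weak equivalence
$$
F(M_i,\tau_i)\to\K_F|_{U_i\times Y}.
$$
Its source is a flat superconnection, so it has coherent cohomology.

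For $s\in U_i$, the small families $(M_i,\tau_i^0(s))$ and $(\Delta_s,0)$ over a point are isomorphic. Hence the restriction of $F(M_i,\tau_i)$ to $\{s\}\times Y$ is homotopy equivalent to $F(\Delta_s)$. The last assertion follows from Lemma \ref{basic}(ii).

(ii) The module $\K_{V_P}$ is the compactly supported \v Cech complex of $\Delta\otimes P$ for the cover $X\times U_i\times Y$. Its augmentation is a homotopy equivalence on germs over $S$. So it represents the direct image of $\Delta\otimes P$ on $S\times Y$, which is $P$.
\end{proof}

\subsection{\sc The Evaluation Morphism}

Let $n=\dim X$, and let $\Lambda\in\C_S$ be the Dolbeault complex of $\omega_S[n]$. For a Fr\'echet complex $H$, integration of $(n,n)$-forms gives a chain map
$$
\int_S:A(S,H)\otimes_{A_S}\Lambda\to H .
$$
It commutes with continuous linear maps of $H$.

For $K\in\C_{S\times Y}$, let $T_K$ be the functor $V_P$ for $Z=X\times S$ and $P=\Delta^\vee\otimes K\otimes\Lambda$. Thus
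$$
T_K(M)=\Hom(\Delta,M)\,\widehat\otimes_{A_S}\,(K\otimes\Lambda),
$$
where the morphisms are taken on $X\times S$. Duality for the diagonal embedding gives $\Delta^\vee\otimes\Lambda\simeq\Delta$. So the direct image of this $P$ on $X\times Y$ is isomorphic to $K$. By Lemma \ref{basic}(i), there is a weak equivalence $K\to P$ of $A_{X\times Y}$-modules. It induces a morphism $V_K\to T_K$ which is a weak equivalence on every object. Hence
\begin{equation}\label{VT}
V_K\simeq T_K\qquad\text{in }\Ho\An(\C_X,\F_Y).
\end{equation}

Given an $A_{S\times Y}$-linear map $\kappa:K\to\K_V$, define a cochain $\ev_\kappa:T_K\to V$ by
\begin{equation}\label{ev}
\ev_\kappa(a_r,\dots,a_1)(c\otimes k)=\pm\int_S f^\tau(a_r,\dots,a_1,c\varepsilon)\,\kappa(k).
\end{equation}
Here $c\in\Hom(\Delta,M_0)$ and $k\in K\otimes\Lambda$, and the $a_i$ are viewed as morphisms of constant families. This is the formula of the $A_\infty$ Yoneda lemma, with its usual sign, followed by integration.

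\begin{lemma}\label{natural}
The cochain $\ev_\kappa$ is analytic, and $\kappa\mapsto\ev_\kappa$ is a chain map. Suppose that $\kappa$ and $\theta:V\to W$ are closed of degree zero, and that the cover is admissible for $\theta$. Then $\theta\,\ev_\kappa$ is analytically homotopic to $\ev_{\K(\theta)\kappa}$.
\end{lemma}

\begin{proof}
Since $K$ is finitely generated and projective as a graded module, $\kappa$ is continuous and takes values in sections supported in fixed compact subsets of the $U_I$. After twisting \eqref{ev} by $\alpha$, the integrand is a finite sum of series from Definition \ref{def}. They have insertions of $\alpha_i$ to the left of $c\varepsilon$, and insertions of $\tau^0(s)$ to its right. For $\alpha$ and $s$ in compact sets, their terms are pointwise bounded multilinear maps on Fr\'echet spaces. By the Banach--Steinhaus theorem they are equicontinuous. Equicontinuity survives integration and passes to the completed tensor product. So $\ev_\kappa$ is well defined and analytic.

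Evaluate the equation of the $A_\infty$-functor $f^\tau$ on $(a_r,\dots,a_1,c\varepsilon)$, apply it to $\kappa(k)$, and integrate. One term contains the differential of $\K_V$ applied to $\kappa(k)$. By the Leibniz rule it splits into a term with $(d\kappa)(k)$, which gives $\ev_{d\kappa}$, and a term with $\kappa(\bar Dk)$. The latter and all the remaining terms make up the differential of $\ev_\kappa$, since $\dbar_S$-exact forms integrate to zero. Thus $\kappa\mapsto\ev_\kappa$ is a chain map.

Treat in the same way the equation which says that $\theta^\tau$ is closed. Let $g$ be the cochain of $W$. The terms $\theta(\dots)f^\tau(\dots,c\varepsilon)$ give $\theta\,\ev_\kappa$. The term $g^\tau(a_r,\dots,a_1,c\varepsilon)\theta_0^\tau$ gives $\ev_{\K(\theta)\kappa}$. The remaining terms give the differential of the cochain \eqref{ev} with $\theta$ in place of $f$. This cochain is analytic by the first paragraph.
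\end{proof}

\subsection{\sc Every Analytic Functor Has a Kernel}

The next lemma takes the place of a generator of the derived category.

\begin{lemma}\label{key}
Let $F$ be an analytic functor with values in $\C_Y$, and let $\kappa:K\to\K_F$ be a weak equivalence. Then, for every $M\in\C_X$, the map $\ev_\kappa:T_K(M)\to F(M)$ has a right inverse up to homotopy.
\end{lemma}

\begin{proof}
Duality for the diagonal gives a morphism $t:\Delta\to\Lambda$ on $X\times S$ whose restriction to $\{x\}\times S$ generates ${\rm Ext}^n(\O_x,\omega_S)$. By Serre duality the composition $\O_S\to\O_x\to\omega_S[n]$ is non-zero. So the integral over $S$ of the composition $\O\to\Delta\to\Lambda$ is a non-zero holomorphic function on $X$. Rescale $t$ to make it equal to $1$.

Let $L\in\C_S$ be the copy of $M$ on $S$. Then $M\otimes\Delta\simeq\Delta\otimes L$. Tensoring the above morphisms with $M$, we obtain closed morphisms in $\C_{X\times S}$,
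$$
M\xrightarrow{\ u\ }\Delta\otimes L\xrightarrow{\ c\ }M\otimes\Lambda,
\qquad\text{with}\quad\int_S cu\sim1_M ,
$$
where $\sim$ denotes homotopy. By Lemma \ref{basic}(i), there is a closed morphism $\hat u:M\to\hD\otimes L$ with $\varepsilon\hat u\sim u$.

The components of $f^\tau$ are $A_S$-multilinear. They can therefore be applied to morphisms with coefficients in DG-modules over $A_S$, and the $A_\infty$-identities are preserved. We regard $\hat u$ as a morphism $M\to\hD$ with coefficients in $L$, and $c$ as a morphism $\Delta\to M$ with coefficients in $L^\vee\otimes\Lambda$. In this way we get a closed morphism on $S\times Y$,
$$
f^\tau(\hat u):F(M)\to\K_F\otimes L .
$$
By Lemma \ref{basic}(i), it is homotopic to $\kappa w$ for a closed morphism $w:F(M)\to K\otimes L$.

Define $\sigma:F(M)\to T_K(M)$ by contracting $L^\vee$ with $L$ in $c\otimes w(v)$. This map is closed and $A_Y$-linear. Up to an overall sign,
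$$
\ev_\kappa\,\sigma\sim\int_S f^\tau(c\varepsilon)f^\tau(\hat u)
\sim\int_S f_1(c\varepsilon\hat u)
=f_1\Bigl(\int_S c\varepsilon\hat u\Bigr)\sim f_1(1_M)\sim1 .
$$
The second homotopy is $\int_Sf^\tau(c\varepsilon,\hat u)$. No twisting remains after it, because $c\varepsilon\hat u$ is a morphism between constant families. The equality holds because $f_1$ is continuous.
\end{proof}

\begin{corll}\label{vanish}
If an analytic functor $G$ with values in $\C_Y$ sends every $\Delta_s$ to a contractible object, then all its values are contractible.
\end{corll}

\begin{proof}
Choose a cover admissible for $G$. By Lemma \ref{kernel}(i), we can apply Lemma \ref{key} with $K=0$.
\end{proof}

\begin{prop}\label{surj}
Under the assumptions of Lemma \ref{key}, the morphism $\ev_\kappa:T_K\to F$ is an isomorphism in $\Ho\An(\C_X,\F_Y)$.
\end{prop}

\begin{proof}
By \eqref{VT} and Lemma \ref{kernel}(i),
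$$
T_K(\Delta_s)\simeq\Phi_K(\O_s)\simeq F(\Delta_s)\qquad\text{in }\D(Y).
$$
So on $\Delta_s$ the morphism $\ev_\kappa$ is a split epimorphism between isomorphic objects. Their endomorphism algebra is finite-dimensional, hence it is an isomorphism.

By Proposition \ref{finite}, we may replace $T_K$ with an isomorphic functor with values in $\C_Y$. The cone of $\ev_\kappa$ then satisfies the hypothesis of Corollary \ref{vanish}. Thus $\ev_\kappa$ is a weak equivalence on every object, and Corollary \ref{object} applies.
\end{proof}

For any $F\in\An(\C_X,\C_Y)$, a weak equivalence $\kappa:K\to\K_F$ exists by Lemmas \ref{kernel}(i) and \ref{basic}(i). Therefore $F\simeq T_K\simeq V_K$, and the functor of Theorem \ref{main} is essentially surjective.

\subsection{\sc Full Faithfulness}

Let $b:P\to P'$ be a closed morphism of degree zero in $\C_{X\times Y}$. Suppose that the induced transformation $V_b$ is the differential of an analytic cochain. Choose a cover admissible for this cochain. Then $\K(V_b)$ is homotopic to zero, and Lemma \ref{kernel}(ii) gives $b=0$ in the derived category. This proves faithfulness.

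Now let $\theta:V_P\to V_{P'}$ be a closed analytic morphism of degree zero. Choose an isomorphism $j:V_P\to F$ as in Proposition \ref{finite}. Take a cover admissible for $\theta$, for $j$, for an inverse of $j$, and for the two homotopies. By Lemma \ref{kernel}(ii), $\K(\theta)$ defines a morphism $b:P\to P'$ in the derived category. After subtracting $V_b$ from $\theta$, we may assume that $\K(\theta)$ vanishes in the derived category. We must show that $\theta\sim0$.

Choose a weak equivalence $\kappa:K\to\K_{V_P}$. Then $\K(j)\kappa$ is a weak equivalence to $\K_F$. By Lemma \ref{natural} and Proposition \ref{surj}, the morphism $j\,\ev_\kappa$ is invertible, and hence so is $\ev_\kappa$. On the other hand, $\K(\theta)\kappa\sim0$ by Lemma \ref{basic}(i). Lemma \ref{natural} gives
$$
\theta\,\ev_\kappa\sim\ev_{\K(\theta)\kappa}\sim0 .
$$
Thus $\theta\sim0$. Since $P\mapsto V_P$ is a DG-functor, the resulting equivalence is triangulated. Theorem \ref{main} is proved.

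\begin{corll}
(i) The category $\C_X$ is analytically saturated: every functor from $\C_X$ to finite complexes of finite-dimensional spaces which is analytic at points is isomorphic to $\Hom(N,-)$ for some $N\in\C_X$.

(ii) The cohomology of the complex of analytic Hochschild cochains of $\C_X$ is ${\rm Ext}^\bullet_{X\times X}(\O_\Delta,\O_\Delta)$.
\end{corll}

\begin{proof}
For (i), take $Y$ to be a point and $N=P^\vee$. The complex in (ii) is the complex of analytic endomorphisms of the identity functor. The kernel of this functor is $\K_{\rm id}=\hD\simeq\O_\Delta$.
\end{proof}

\section{Derived Partners of a Complex Manifold}\label{partners}

We call $Y$ a {\em partner} of $X$ if there is a functor $\C_Y\to\C_X$, analytic at points, which induces an equivalence of homotopy categories. By Theorem \ref{main}, this happens exactly when there is a Fourier--Mukai equivalence. Serre duality shows that a transform $\Phi_K:\D(Y)\to\D(X)$ has a right adjoint with kernel $K^\vee\otimes\omega_Y[\dim Y]$. So being partners is an equivalence relation. We now determine how much of a manifold it remembers.

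\subsection{\sc Countability}

There are countably many isomorphism classes of graded smooth vector bundles on $X$. Choose one bundle in each class, and let $\MM_X$ be the disjoint union of the sets of flat superconnections on them, with the $C^\infty$ topology. This space has a countable base.

For $M,M'\in\MM_X$, the complex $\Hom(M,M')$ is elliptic, and its Laplacian depends continuously on the pair. We use three standard consequences. The dimensions of the cohomology groups are upper semicontinuous. The Euler characteristic is locally constant. On a set where $\dim H^0$ is constant, the space of harmonic elements of degree zero varies continuously in the $C^\infty$ topology.

Let $K\in\C_{Y\times X}$, and write $K_y$ for its restriction to $\{y\}\times X$. Local trivializations along $Y$ make $y\mapsto K_y$ a continuous map to $\MM_X$ near each point. Put
$$
\Omega(K)=\{M\in\MM_X:\ M\simeq K_y\text{ in }\D(X)\text{ for some }y\in Y\}.
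$$

\begin{lemma}\label{open}
If $\Phi_K$ is fully faithful, then $\Omega(K)$ is open in $\MM_X$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the right adjoint, and let $M\simeq K_y$, so that $\Psi M\simeq\O_y$. Fix a coordinate ball $U$ around $y$. The support of $\Psi M'$ is the set of points $y'$ for which $\Hom(K_{y'},M')$ has non-zero cohomology. By semicontinuity and the compactness of $Y\setminus U$, this support lies in $U$ for all $M'$ near $M$. It is a compact analytic subset of a ball, hence finite.

Next, $\RR\Gamma(Y,\Psi M')=\RR\Hom(\Phi_K\O_Y,M')$. For $M'$ near $M$ this is $\CC$ in degree zero, by semicontinuity and the constancy of the Euler characteristic. Since the support is finite, $\Psi M'\simeq\O_{y'}$ for some $y'\in U$.

It follows that $H^0\Hom(K_{y'},M')$ is one-dimensional, as is $H^0\Hom(K_y,M)$. If $U$ is small and $M'$ is close to $M$, the first group therefore has a harmonic generator close to a homotopy equivalence $K_y\to M$. The cone of this generator has exact fibres, since exactness is an open condition and $X$ is compact. By Lemma \ref{basic}(ii), $K_{y'}\simeq M'$.
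\end{proof}

\begin{lemma}\label{graph}
Let $\Phi_K:\D(Y)\to\D(X)$ and $\Phi_{K'}:\D(Y')\to\D(X)$ be fully faithful. If $\Omega(K)=\Omega(K')$, then $Y$ and $Y'$ are biholomorphic.
\end{lemma}

\begin{proof}
The objects $K_y$ are non-zero and mutually orthogonal, and so are the $K'_{y'}$. So the relation $K_y\simeq K'_{y'}$ is the graph of a bijection $Y\to Y'$, and it is equivalent to $\RR\Hom(K_y,K'_{y'})\ne0$. The graph is thus the support of the direct image of $K^\vee\otimes K'$ on $Y\times Y'$. By Grauert's theorem it is a compact analytic set. Its two projections are holomorphic homeomorphisms onto manifolds, hence isomorphisms for the reduced structure.
\end{proof}

\begin{theo}\label{count}
Let $X$ be a compact complex manifold. Up to biholomorphism, there are at most countably many compact complex manifolds $Y$ with a functor $\C_Y\to\C_X$ which is analytic at points and fully faithful on homotopy categories. In particular, $X$ has at most countably many partners.
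\end{theo}

\begin{proof}
By Theorem \ref{main}, such a functor has a kernel $K$. Fix a countable base of $\MM_X$. By Lemma \ref{open}, each $K_y$ lies in a basic open set $W_y\subset\Omega(K)$. This set also contains $K_{y'}$ for $y'$ near $y$, in the chosen trivialization. Since $Y$ is compact, finitely many of the $W_y$ contain a representative of every $K_{y'}$. Then $\Omega(K)$ consists exactly of the objects isomorphic in $\D(X)$ to a point of this finite union. So there are countably many possibilities for $\Omega(K)$, and each determines $Y$ by Lemma \ref{graph}.
\end{proof}

\subsection{\sc Reconstruction}

In some situations there is no ambiguity at all. The first statement below restores Gabriel's reconstruction theorem. The second is a non-algebraic counterpart of the theorem of Bondal and Orlov \cite{BO}, and uses the Serre functor in the same way. It applies, for example, to the Inoue surfaces without curves.

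\begin{prop}\label{recon}
Let $\C_Y\to\C_X$ be analytic at points and induce an equivalence. Then $Y\simeq X$ in each of the following cases:

(i) the equivalence identifies the categories of coherent sheaves;

(ii) every proper analytic subset of $X$ is finite, and $\omega_X$ is not torsion.
\end{prop}

\begin{proof}
Let $K$ be the kernel. In case (i), the equivalence matches the simple objects of the two abelian categories, which are the structure sheaves of points. So $\Omega(K)=\Omega(\Delta)$, and Lemma \ref{graph} applies.

In case (ii), compatibility with Serre functors gives $\dim X=\dim Y$ and $K_y\otimes\omega_X\simeq K_y$. If a cohomology sheaf of $K_y$ had rank $r>0$, taking determinants would show that $\omega_X^{\otimes r}$ is trivial. So $K_y$ has finite support. It has only scalar endomorphisms and no negative self-extensions, hence $K_y\simeq\O_x[k]$ (the proof of \cite[Lemma 4.5]{H} applies). The shift $k$ is locally constant in $y$, by Lemma \ref{open} for $\Delta[k]$. Every point $x$ occurs, since otherwise $\O_x$ would be orthogonal to all $K_y$. Thus $\Omega(K)=\Omega(\Delta[k])$.
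\end{proof}

\begin{ex}
By part (i), Verbitsky's equivalences between non-isomorphic K3 surfaces are not induced by any functor analytic at points. More is true. A K3 surface with trivial Picard group is Fourier--Mukai equivalent to no other K3 surface \cite[\S4]{HMS}. So, by Theorem \ref{main}, the analytic equivalence class of $\C_X$ distinguishes all generic K3 surfaces.
\end{ex}

\subsection{\sc Complex Tori}

With Lemmas \ref{open} and \ref{graph}, Orlov's argument for abelian varieties \cite{O2} extends to all tori.

\begin{prop}
A complex torus has only finitely many partners among complex tori.
\end{prop}

\begin{proof}
For a torus $X$, the group $G=X\times{\rm Pic}^0(X)$ acts on $\D(X)$ by translations and tensor products. Let $\Gamma_g\in\D(X\times X)$ be the kernel of $g\in G$. The family $\Gamma$ defines a Fourier--Mukai equivalence $\D(G)\to\D(X\times X)$. It is composed of an automorphism of $X\times X$ and of Mukai's equivalence, which holds for all complex tori (see \cite{AB}).

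Let the torus $X'$ be a partner of $X$, with corresponding $G'$ and $\Gamma'$. Conjugating $\Gamma'$ by the kernel of the equivalence gives a family $\Gamma''$, which defines an equivalence $\D(G')\to\D(X\times X)$. Both $\Gamma$ and $\Gamma''$ turn addition into convolution, and $\Gamma''_0\simeq\Gamma_0\simeq\O_\Delta$. By Lemma \ref{open}, the elements $g'$ with $\Gamma''_{g'}\in\Omega(\Gamma)$ form an open subgroup of $G'$, hence all of $G'$. By symmetry $\Omega(\Gamma'')=\Omega(\Gamma)$, and Lemma \ref{graph} gives $G'\simeq G$. So $X'$ is a direct factor of $G$.

A direct factor is determined up to isomorphism by the projective module $eR$, where $e$ is its idempotent in $R=\End(G)$. This module is determined by its reduction modulo the nilpotent ideal $J=R\cap{\rm rad}(R\otimes{\mathbb Q})$. The reduction is a lattice of bounded rank over the order $R/J$ in a semisimple algebra. There are finitely many such lattices by the Jordan--Zassenhaus theorem.
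\end{proof}

\appendix
\section*{Appendix}
\stepcounter{section}

Here we prove the analytic statement used in Proposition \ref{finite}. Models of finite rank for direct images are known \cite{Bl,AB}. We need in addition a homotopy for which the perturbation series converges.

\begin{lemma}\label{hodge}
Let $Q\in\C_{Z\times Y}$, and let $V$ be $Q$ regarded as an object of $\F_Y$. There are $N\in\C_Y$, mutually inverse homotopy equivalences $i:N\to V$ and $p:V\to N$, and a homotopy $h$ with $[\bar D,h]=1-ip$, such that the map
$$
(\alpha,v)\mapsto(1+h\alpha)^{-1}v
$$
exists and is holomorphic for $v\in V$ and $\alpha$ near zero in $\End^1(Q)$.
\end{lemma}

\begin{proof}
By Grauert's theorem and Lemma \ref{basic}(i), there is a weak equivalence $i:N\to V$ with $N\in\C_Y$. Let $C=V\oplus N[1]$ be its cone. Write the differential of $C$ as $d'+d''$, where $d'$ preserves the form degree along $Y$ and $d''$ raises it. Then $d'$ is a family of differentials on the spaces
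$$
C_y=Q|_{Z\times\{y\}}\oplus N_y[1].
$$
Each $C_y$ is exact. Indeed, $i_y$ is the composition of the derived fibre of $i$ with the base change isomorphism.

Choose Hermitian metrics, and let $H^m_y$ be the Sobolev completion of $C_y$ along $Z$. These spaces form smooth Hilbert bundles $H^m$ on $Y$. The Fr\'echet space $C$ is the projective limit of the spaces of $C^k$ forms on $Y$ with values in $H^m$. We say that an $A_Y$-linear operator has {\em order $-1$} if, for every $m\ge0$, it is given by a form on $Y$ with values in the bounded operators $H^m\to H^{m+1}$, smooth in the operator norm.

Consider $D=d'+d'^*$. On $C_y$, it differs from a formally self-adjoint elliptic operator of order one on $Z$ by a smoothing operator of finite rank. So $D:H_y^{m+1}\to H^m_y$ is Fredholm of index zero. An element of its kernel is smooth, closed and coclosed, and it vanishes because $C_y$ is exact. Hence $D$ is invertible, and $D^{-1}$ has order $-1$. The operator $h_0=d'^*D^{-2}$ also has order $-1$, and $[d',h_0]=1$.

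Locally on $Y$, the operator $d''$ is the sum of $\dbar_Y$ and a smooth family of operators bounded on each $H^m$. So $\nu=[d'',h_0]$ has order $-1$. It is nilpotent, since it raises the form degree along $Y$. Thus $h_0(1+\nu)^{-1}$ is a contraction of $C$ of order $-1$. Its matrix entries give $p$, $h$, and a homotopy $pi\sim1$.

An element $\alpha\in\End^1(Q)$ acts by multiplication, so it is bounded on every Sobolev space. Let $B$ be the open set of those $\alpha$ for which $h\alpha$ has norm less than one on $\Lambda^{0,\bullet}_y\otimes H_y^0$ for all $y$. For $\alpha\in B$, the operator $1+h\alpha$ is invertible there. If $(1+h\alpha)v=w$ and $w$ is of class $H^m$, then the relation $v=w-h\alpha v$ shows inductively that $v$ is of class $H^m$. So $1+h\alpha$ is invertible on every $H^m$, with the same $B$.

For all $k$ and $m$, the map $\alpha\mapsto1+h\alpha$ is a continuous affine map to the Banach algebra of $C^k$ families of bounded operators on $\Lambda^{0,\bullet}\otimes H^m$. Its values on $B$ are invertible, so the inverse is holomorphic in $\alpha\in B$. Passing to the projective limit over $k$ and $m$ proves the lemma.
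\end{proof}

\end{document}
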